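# Finite generalized polygons with an edge-transitive point graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** By the theorem of Ostrom and Wagner, a finite projective plane with a 2-transitive collineation group is Desarguesian. Bamberg, Li and Swartz proved a counterpart for generalized quadrangles, assuming transitivity both on ordered pairs of collinear points and on ordered pairs of concurrent lines. We show that for large orders the hypothesis on lines can be dropped, the pairs may be unordered, and the conclusion extends to hexagons and octagons. Thus all but finitely many finite thick generalized quadrangles, hexagons and octagons with an edge-transitive point graph are Moufang. No primitivity is assumed. For quadrangles of every order, we also extend the Bamberg–Li–Swartz classification from ordered to unordered pairs.

## 1. Introduction

A *generalized $n$-gon* is a point-line geometry whose incidence graph has diameter $n$ and girth $2n$. It is *thick* if all valencies are at least three. A finite thick generalized $n$-gon has an *order* $(s,t)$, with $s+1$ points on each line and $t+1$ lines on each point, and $n\in\{3,4,6,8\}$. Its *point graph* joins two points when they are collinear. The simple groups of Lie type of relative rank two give the *Moufang* polygons [10]. For $n=4$ these are the *classical* quadrangles, among which we count the duals. The central problem on the symmetry of quadrangles is the following.

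**Conjecture 1.1** (Kantor [16]). *Up to duality, the only non-classical finite thick flag-transitive generalized quadrangles are the one of order $(3,5)$ and the one of order $(15,17)$ coming from the Lunelli–Sce hyperoval.*

The conjecture is known under distance-transitivity [7], under antiflag-transitivity [3], and, by Bamberg, Li and Swartz [4], for groups transitive on ordered pairs of collinear points and on ordered pairs of concurrent lines. Very recently Burness, Feng and Lu [8] proved it for groups that are primitive on both points and lines. Less is known for hexagons and octagons. The distance-transitive ones are classified [7], and a point-primitive group is almost simple of Lie type [2], but we know of no classification under the hypothesis of [4].

Our main result keeps less than half of that hypothesis and covers all three kinds of polygon. It depends on the Classification of Finite Simple Groups.

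**Theorem 1.2.** *There is an absolute constant $s_0$ with the following property. Let $\mathcal S$ be a finite thick generalized $n$-gon of order $(s,t)$, with $n\in\{4,6,8\}$ and $s>s_0$. Suppose that a collineation group $G$ is transitive on unordered pairs of collinear points. Then $\mathcal S$ is the Moufang polygon of a simple group $T$ of Lie type, and $T\le G\le\operatorname{Aut}(T)$.*

Since $t\le s^3$, there are only finitely many non-Moufang examples. For quadrangles we also have a result without a lower bound, which contains the main theorem of [4] (and uses it).

**Theorem 1.3.** *Suppose that a collineation group of a finite thick generalized quadrangle is transitive on unordered pairs of collinear points and on unordered pairs of concurrent lines. Then the quadrangle is classical or, up to duality, has order $(3,5)$.*

The two exceptions in Conjecture 1.1 admit all translations and homotheties of $\mathrm{AG}(3,4)$ and $\mathrm{AG}(3,16)$ respectively, so their point graphs are edge-transitive. Hence $s_0\ge15$. We expect that $s_0=15$ works, but we do not prove this, and we give no numerical value for $s_0$. Conjecture 1.1 remains open.

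After the background in Section 2, the proof of Theorem 1.2 runs as follows.

- We show that $|G|$ is polynomially bounded in $s$. The group induced on a line is then affine or of Lie type, and determines a prime $p$ (Proposition 3.3).
- We find a point-transitive normal subgroup which, modulo a normal $p$-subgroup, is a product of groups of Lie type in characteristic $p$ (Proposition 4.1).
- If the group on a line is of Lie type, a computation in a Hecke algebra modulo $p$ identifies the polygon (Theorem 5.1).
- If it is affine, a point stabilizer contains the normalizer of a split torus (Lemma 6.1). This is impossible in quadrangles (Theorem 7.5) and in hexagons and octagons (Theorem 8.1).

Theorem 1.3 is proved in Section 9.

## 2. Background

For an integer $x$ and a prime $r$, we write $x_r$ for the $r$-part of $x$.

### 2.1. Generalized polygons

Let $\mathcal S$ be a finite thick generalized $n$-gon of order $(s,t)$, where $n\in\{4,6,8\}$, with point set $\mathcal P$ and line set $\mathcal L$. Put $v=|\mathcal P|$ and $v_0=\sum_{i<n/2}(st)^i$.

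**Lemma 2.1** ([20, Chapters 1, 2], [23, Chapter 1]).

1. *$v=(s+1)v_0$ and $|\mathcal L|=(t+1)v_0$.*
2. *$t\le s^3$ and $s\le t^3$, and $t\le s^2$ if $n=4$. If $n=6$ then $st$ is a square, and if $n=8$ then $2st$ is a square.*
3. *The nontrivial eigenvalues $\theta$ of the incidence graph satisfy $\theta^2\le2(s+t)$. If $n=4$, the point graph has eigenvalues $s(t+1)$, $s-1$ and $-t-1$.*
4. *If $n=4$, a subquadrangle of order $(s',t')$ has $s'=s$ or $s't'\le s$, and dually.*
5. *(Benson) If $n=4$ and some collineation maps no point to itself or to a collinear point, then $s+t$ divides $st+1$.*

If a group fixes a flag, then its fixed subgraph in the incidence graph is connected. It is either a tree or a (possibly non-thick) sub-$n$-gon, in which all valencies are at least two. It is thick if it contains an apartment whose vertices each have three fixed neighbours.

**Lemma 2.2.** *Let $t\ge2c$, where $c\ge 1$. Let $\Omega$ be a nonempty set of points, each lying on at least $(t+1)/c$ lines contained in $\Omega$. Then $|\Omega|\ge v/(2c)^3$.*

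*Proof.* Counting outwards from a line in $\Omega$ gives $|\Omega|\ge(s+1)\sum_{i<n/2}(st/2c)^i$. ∎

**Lemma 2.3.** *A proper thick subpolygon of order $(s',t')$ satisfies $s't'\le16(st)^{3/4}$.*

*Proof.* For $n=4$ use Lemma 2.1(4). Let $n\ge6$, assume by duality that $s'<s$, and use primes for the subpolygon. Each of its lines has a point outside it, lying on $t$ further lines, and all the lines so obtained are distinct. So $|\mathcal L|\ge t|\mathcal L'|$, whence $v_0'/v_0\le\frac12$. Apply the expander mixing lemma to $\mathcal P'$ and $\mathcal L'$ and divide by the number of flags of the subpolygon:
$$1\le\frac{v_0'}{v_0}+\sqrt{\frac{2(s+t)}{(s'+1)(t'+1)}}.$$
Hence $s't'\le8(s+t)\le16(st)^{3/4}$. ∎

**Theorem 2.4** ([1, Corollary 1.5]). *A thick quadrangle with a point-primitive, line-transitive group having a point-regular abelian normal subgroup has order $(3,5)$ or $(15,17)$.*

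### 2.2. Groups of Lie type

Let $X$ be a direct product of boundedly many simple groups $T$ of Lie type in characteristic $p$, of bounded rank. Assume that their field parameters $q_T$ are sufficiently large. Let $B=UH$ be a Borel subgroup, where $U$ is a Sylow $p$-subgroup and $H$ is a Cartan subgroup. Let $N$ be the monomial subgroup, and $W=N/H$ the Weyl group with its set $S$ of simple reflections. Write $X_I$ for the standard parabolic subgroup of type $I\subseteq S$. We use the following standard facts; see [12, Chapters 2–4].

**(L1)** (Borel–Tits) A nontrivial $p$-subgroup $R$ lies in the unipotent radical of a proper parabolic subgroup that is invariant under all automorphisms of $X$ preserving $R$.

**(L2)** A parabolic subgroup containing $H$ is $N$-conjugate to a standard one. In particular, no proper parabolic subgroup contains $N$.

**(L3)** Up to bounded factors, $|X|$ equals $|U|^2|H|$. Abelian $p'$-subgroups have order $O(|H|)$. The $p'$-elements of $T$ have order dividing $q_T^J-1$, for a bounded integer $J$.

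**(L4)** If $|H:H_0|\le2$, then an $H_0$-invariant subgroup of $U$ is generated by its intersections with the root groups $U_\xi$. Outside the Suzuki and Ree families, each intersection is $1$, $Z(U_\xi)$ or $U_\xi$.

Facts like (L4) go back to Seitz [21]. Its first assertion follows by coprime action, since the centralizer in $U$ of $C_{H_0}(U_\xi)$ is $U_\xi$.

### 2.3. Linear groups

**Theorem 2.5** (Larsen–Pink [17, Theorem 0.2]). *A finite linear group $Y$ of bounded degree in characteristic $p$ has normal subgroups $Y_3\le Y_2\le Y_1$ such that $|Y:Y_1|$ is bounded, $Y_1/Y_2$ is a direct product of simple groups of Lie type in characteristic $p$, $Y_2/Y_3$ is an abelian $p'$-group, and $Y_3$ is a $p$-group.*

The number and the ranks of these simple factors are bounded, because the sectional $r$-rank of $Y$ is bounded for $r\ne p$.

Let $\Phi_j^*(2)$ be the largest divisor of $2^j-1$ that is coprime to $2^i-1$ for all $i<j$. The next statement is a special case of [5, Theorem 3.1], which refines [13].

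**Theorem 2.6.** *For large $a$, an irreducible subgroup of $\mathrm{GL}_{2a}(2)$ of order divisible by $\Phi^*_{2a-2}(2)$ contains a classical group of dimension $2a$ over $\mathbb F_2$ or of dimension $a$ over $\mathbb F_4$. In particular, its order is at least $2^{a^2/3}$.*

**Lemma 2.7.** *Let $y\ne1$ be an irreducible automorphism of an elementary abelian $p$-group $V$. Suppose that a finite solvable linear group $Y$ of degree $\nu$, in characteristic other than $p$, maps onto $V\rtimes\langle y\rangle$. Then $\log|y|=O(\sqrt\nu\,\log^2(2\nu))$.*

*Proof.* The group $V\rtimes\langle y\rangle$ has no nontrivial normal $p'$-subgroup. So we may assume that $Y$ is completely reducible over an algebraically closed field. Then $Y$ permutes the summands of a decomposition into at most $\nu$ subspaces, and the stabilizer of each summand acts primitively on it.

Modulo scalars, a solvable primitive group of degree $j=\prod r^{i}$ has order dividing $c(j)=j^2\prod|\mathrm{Sp}_{2i}(r)|$ by [22], and $\log c(j)=O(\log^2 j)$. At most $\sqrt{2\nu}$ distinct degrees $j$ occur. By Landau's theorem, a permutation of degree $\nu$ has order $\exp O(\sqrt{\nu\log\nu})$.

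Hence every element of $Y$ has a power, with exponent $\exp O(\sqrt\nu\log^2(2\nu))$, that is scalar on every summand. Such elements form an abelian normal subgroup, and its image lies in $V$. ∎

## 3. The action on a line

Theorem 1.2 will follow once we show that any sequence as below has a term satisfying its conclusion.

**Hypothesis 3.1.** *The integer $n\in\{4,6,8\}$ is fixed, and $(\mathcal S,G)$ runs through an infinite sequence with $s\to\infty$. Each $G$ is transitive on unordered pairs of collinear points of the finite thick generalized $n$-gon $\mathcal S$.*

We assume this throughout Sections 3–8. Asymptotic notation refers to the sequence, and we pass to subsequences freely.

Let $(P,\ell)$ be a flag, and let $\Lambda$ be the group induced by $G_\ell$ on $\ell$. It is 2-homogeneous, hence primitive, and $G$ is flag-transitive. By connectivity, a normal subgroup of $G$ with two collinear points in one orbit is transitive on points. Put $\sigma=s/\gcd(2,s)$.

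**Lemma 3.2.** *Every orbit of $G_P$ on $\mathcal P\setminus\{P\}$ has length divisible by $\sigma$. In particular, every block of imprimitivity has size $1$ modulo $\sigma$.*

*Proof.* Let $\Omega$ be such an orbit. Let $\Omega_\ell$ consist of the points of $\Omega$ whose nearest point on $\ell$ is not $P$. Projection maps $\Omega_\ell$ equivariantly to $\ell\setminus\{P\}$, where the orbits of $G_{P\ell}$ have length $s$ or $s/2$. So $\sigma$ divides $|\Omega_\ell|$. If the points of $\Omega$ are opposite $P$, then $\Omega=\Omega_\ell$. Otherwise $\Omega$ is the disjoint union of the sets $\Omega_m$, as $m$ runs over the lines on $P$. ∎

**Proposition 3.3.** *We have $|G|=s^{O(1)}$. One of the following holds, where $q_0$ is a power of a prime $p$ and $d=O(1)$.*

- **(L)** *The socle of $\Lambda$ is $\mathrm{PSL}_d(q_0)$, $\mathrm{PSU}_3(q_0)$, $\mathrm{Sz}(q_0)$ or $\mathrm{Ree}(q_0)$, in its natural action.*
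- **(A)** *$s+1=q=p^a=q_0^d$ and $\Lambda\le\mathrm{A\Gamma L}_d(q_0)$ contains the translations. Either $d=1$, or $\Lambda_P$ normalizes and contains $\mathrm{SL}_d(q_0)$, $\mathrm{Sp}_d(q_0)$ or $G_2(q_0)$ (with $d=6$).*

*Proof.* We first claim that if the stabilizer in $\Lambda$ of some $O(1)$ points fixes at least $s^{1/d}$ points, where $d\ge1$, then $|G|\le s^{O(\log2d)}$.

Stabilize those points, an apartment through $\ell$, and a third neighbour of each vertex of the apartment. The fixed structure is a thick subpolygon, of order $(s_1,t_1)$ with $s_1t_1\ge s^{1/d}$. Now stabilize further vertices, one at a time, each outside the current fixed structure. By Lemma 2.3, the product $x$ of the two parameters strictly increases at each step and becomes at least $(x/16)^{4/3}$. So we reach $\mathcal S$ after $O(\log 2d)$ steps. Each step has index $s^{O(1)}$, which proves the claim.

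The claim always applies with $d=\log_2s$, so $|G|\le s^{O(\log\log s)}$. This excludes the alternating groups and the groups $\mathrm{Sp}_{2j}(2)$ from the classification of 2-homogeneous groups [9, Tables 7.3, 7.4], [15]. For large $s$, only (L) and (A) remain, with $d$ not yet bounded. Put $d=2$ for the unitary, Suzuki and Ree groups.

In every case $|\Lambda|\ge s^{d/4}$. The claim applies with this $d$, since boundedly many points suffice to fix a projective or affine line pointwise (or all of $\ell$, in the rank one cases). Hence $d=O(\log2d)$, so $d$ is bounded and $|G|=s^{O(1)}$. ∎

**Lemma 3.4.** *There are a constant $\varepsilon>0$, an elementary abelian $p$-subgroup $V\le\operatorname{soc}\Lambda$, and a $p'$-element $y\in\Lambda_P$ normalizing $V$, such that $y^c$ acts nontrivially and irreducibly on $V$ for $1\le c\le s^\varepsilon$. In case (A), $V$ is the translation group and $y$ is multiplication by an element of $\mathbb F_q$.*

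*Proof.* In case (L), take the centre of a root group, of order $q_0$, and a diagonal element acting on it with order at least $(q_0-1)/2$. In case (A), take $y$ in a Singer cycle. We can choose its order to be at least $\sigma/a$ if $d=1$, and to be $(q-1)/(q_0-1)$, $q^{1/2}+1$ or $q^{1/3}-q^{1/6}+1$ in the other three cases. For small $\varepsilon$, the scalar by which $y^c$ acts lies in no proper subfield. ∎

## 4. Reduction to groups of Lie type

**Proposition 4.1.** *Let $X_0\trianglelefteq G$ be such that $(X_0)_\ell$ is transitive on $\ell$. There are a $p$-subgroup $E\le(X_0)_\ell$ inducing $V$, and a $p'$-element $\hat y\in G_{P\ell}$ inducing $y$ and normalizing $E$, such that $X=\langle E^G\rangle$ and $K=O_p(X)$ have the following properties.*

1. *$X_\ell$ induces a group containing $\operatorname{soc}\Lambda$, and $X$ is transitive on points.*
2. *$X/K$ is a central product of boundedly many quasisimple groups, possibly none. Their simple quotients $T$ are of Lie type in characteristic $p$ and of bounded rank, with $q_T\ge s^\delta$ for a constant $\delta>0$.*
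3. *In case (A), each $q_T=p^f$ satisfies $a\mid Jf$, with $J$ bounded.*

*Proof.* Take a Sylow $p$-subgroup of the preimage of $V$ in $(X_0)_\ell$. By the Frattini argument it is normalized by a $p'$-element $\hat y$ inducing $y$. Inside it, choose $E$ minimal among the $\hat y$-invariant subgroups inducing $V$. Maschke's theorem gives $E/\Phi(E)\cong V$. Statement (1) holds because $\Lambda$ is primitive.

Suppose that a homomorphism of $E\langle\hat y\rangle$ is nontrivial on $E$. Its kernel meets $E$ inside $\Phi(E)$, so its image maps onto $V\rtimes\langle y'\rangle$, where $y'$ is the automorphism induced by $y$. Since $|y'|>s^\varepsilon$, Lemma 2.7 gives:

$(*)$ *$E$ lies in the kernel of every representation of $G$ of degree $O(\log s)$ in characteristic other than $p$.*

Let $F$ be a chief factor of $G$, so that $\log|F|=O(\log s)$. If $F$ is an abelian $p'$-group, then $E$ centralizes $F$ by $(*)$.

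Now let $F=T^k$ with $T$ nonabelian simple. Since $|\operatorname{Out}T|=O(\log|T|)$, the group $\operatorname{Out}(T)\wr S_k$ has a faithful permutation representation of degree $O(\log s)$. So $E$ induces inner automorphisms on $F$. If $T$ is not of Lie type in characteristic $p$, then $\operatorname{Aut}T$ has a faithful representation of degree $O(\log|T|)$ in another characteristic. Indeed, one may use a permutation module for alternating and sporadic groups, and otherwise the Lie algebra over the prime field (induced from a subgroup of index two if necessary). In this case $E$ centralizes $F$ by $(*)$.

Suppose then that $E$ acts nontrivially on $F=T^k$. By Landau's theorem, $\hat y^c$ is inner on $F$ for some $c=s^{o(1)}$. The image of $E$ in some factor $T$ is nontrivial and $\hat y^c$-invariant. It has $V$ as a quotient, because $y^c$ is irreducible. Thus $T$ has a $p'$-element acting as $y^c$ on a section $V$, and this element has order at least $s^{\varepsilon-o(1)}$.

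If $T$ has rank $j$, then its elements have order at most $q_T^{O(j)}$, while $q_T^{j^2/2}\le|T|\le s^{O(1)}$. Hence $j$ is bounded and $q_T\ge s^\delta$. In case (A), (L3) and the irreducibility of $y^c$ give $a\mid Jf$.

It follows that $X$ induces inner automorphisms on every chief factor of $G/O_p(G)$ within its generalized Fitting subgroup. So the image $X/K$ of $X$ lies in that subgroup (cf. [14, X.13]). It is normal and generated by $p$-elements, so it is a product of components. Each of these belongs to a chief factor on which $E$ acts nontrivially, and there are boundedly many because $|G|=s^{O(1)}$. ∎

We keep this notation, with $X_0=G$ unless stated otherwise. If $K$ is intransitive on points, let $\bar{\mathcal P}$ be the set of its orbits, and use bars for the groups induced on $\bar{\mathcal P}$. By Lemma 3.2, the orbits of $\bar G_{\bar P}$ on $\bar{\mathcal P}\setminus\{\bar P\}$ have lengths divisible by $\sigma$. Consequently:

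$(**)$ *An $r$-subgroup $R\le\bar G$ with $|\bar G:R|_r<\sigma_r$ fixes exactly one element of $\bar{\mathcal P}$.*

**Lemma 4.2.** *If $K$ is intransitive, then $\bar X$ is a direct product of simple groups as in Proposition 4.1, $C_{\bar G}(\bar X)=1$, and $e:=|\bar G:\bar X|=s^{o(1)}$.*

*Proof.* The group $Z=C_{\bar G}(\bar X)$ is semiregular, so $|Z|\equiv1\pmod\sigma$. Also $|\bar G:\bar XZ|\le|\operatorname{Out}\bar X|=s^{o(1)}$. Suppose that $1\ne z\in Z$. As $\bar G=\bar X\bar G_{\bar P}$, the $\bar G_{\bar P}$-orbit of $\bar P^z$ has length $|z^{\bar G}|$, which divides $|Z|\,|\bar G:\bar XZ|$. Then $\sigma$ divides $|\bar G:\bar XZ|$, a contradiction. So $Z=1$, and the rest follows. ∎

From now on, $B,U,H,N,W,S$ refer to $\bar X$.

## 5. Almost simple action on a line

**Theorem 5.1.** *In case (L), $X$ is simple, $\mathcal S$ is its Moufang polygon, and $G\le\operatorname{Aut}X$.*

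*Proof.* Here $\sigma_p\ge q_0/2\ge s^{\delta'}$ for a constant $\delta'>0$. The $K$-orbits have $p$-power size congruent to $1$ modulo $\sigma$, so $K=1$. By $(**)$, $U$ fixes a unique point, which we take to be $P$. So $B$ fixes $P$, and $X_P=X_J$ for some $J\subset S$. Let $\Theta$ be the set of $w\in W$ for which $P^w$ is adjacent to $P$. It is a union of double cosets of $W_J$.

*Step 1: $U$ fixes a line on $P$.* This is clear unless $p\mid t+1$, which we now assume. Let $A_i$ be the distance-$i$ matrix of the point graph. As $p\mid s$, the intersection numbers give $(A_1+1)A_i\equiv A_{i+1}\pmod p$ for $1\le i<n/2-1$, and $(A_1+1)A_{n/2-1}\equiv(t+1)A_{n/2}\equiv0$. Hence $A_1(A_1+1)^{n/2-1}\equiv0$.

Let $\tau_w$ ($w\in W$) be the standard basis of the Hecke algebra of $(X,B)$ over $\mathbb F_p$. The pull-back of $A_1$ to the chambers is $h=\sum_{w\in\Theta}\tau_w$. Since $|X_J:B|\equiv1\pmod p$, we have $h(h+1)^{n/2-1}=0$. This is a 0-Hecke algebra [18]: for $\alpha\in S$, the product $\tau_w\tau_\alpha$ is $\tau_{w\alpha}$ if $w\alpha$ is longer than $w$, and is $-\tau_w$ otherwise.

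Choose $I\subseteq S$ minimal with $\Theta\cap W_I\ne\emptyset$, and let $w_I$ be the longest element of $W_I$. Sending $\tau_\alpha$ to $0$ for $\alpha\notin I$ defines an algebra homomorphism. It maps $h$ to $h_I=\sum_{w\in\Theta\cap W_I}\tau_w$. The equation for $h$ shows that $h_I\in h_I^j\,\mathbb F_p[h_I]$ for every $j$. Each $w\in\Theta\cap W_I$ involves all elements of $I$, so a long product of these $\tau_w$ is $\pm\tau_{w_I}$. Thus $h_I$ is a multiple of $\tau_{w_I}$, that is, $\Theta\cap W_I=\{w_I\}$. As $\Theta W_J=\Theta$, also $I\cap J=\emptyset$.

So the chambers of $X_I/B$ give distinct points, and two of these points are collinear exactly when the chambers are opposite. Each chamber is opposite a proportion $1-o(1)$ of the others. If $|I|\ge2$, take two adjacent chambers, a third opposite both, and a fourth opposite all three. This gives two noncollinear common neighbours of two collinear points, which is impossible. So $|I|=1$. The points $P^{X_I}$ are then pairwise collinear, and $U$ fixes their line.

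*Step 2: line stabilizers are parabolic.* Let $\ell$ be the line just found. By the Bruhat decomposition, every $U$-orbit of points contains some $P^w$. So $\ell$ contains two points fixed by $H$. Therefore $B\le X_\ell$, and $X_\ell=X_I$ for a new subset $I\subset S$. Choose $\alpha\in I\setminus J$; then $P^\alpha\in\ell$.

By conjugacy, every $X_P$-orbit of lines on $P$ contains a $B$-invariant line, and each such line contains $P^\gamma$ for some $\gamma\in S\setminus J$. Since $t+1>|S|$, these orbits are nontrivial, so there is $\beta\in J\setminus I$. Moreover $X_\ell$ is 2-transitive on $\ell$, so $\Theta\subseteq\bigcup_{\gamma\notin J}W_J\gamma W_J$. The point graph has diameter $n/2$. Hence:

$(\dagger)$ *Every element of $W$ has a reduced expression with at most $n/2$ letters outside $J$.*

*Step 3: the diagram.* Let $\alpha\beta$ have order $m$. The reflection $\alpha$ fixes $\ell$ and moves $P$, while $\beta$ fixes $P$ and moves $\ell$. So the images of $(P,\ell)$ under $\langle\alpha,\beta\rangle$ form a closed walk of length $2m$ without backtracking. Thus $m\ge n$. Applying $(\dagger)$ to the longest element $w_0$ of $\langle\alpha,\beta\rangle$ gives $m=n$.

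Suppose that $\gamma\in S\setminus J$ and $\gamma\ne\alpha$. Every reduced expression of $\gamma w_0$ contains $\gamma$ and has one of $w_0$ as a subword, contrary to $(\dagger)$. So $J=S\setminus\{\alpha\}$, and $X$ is simple because it is faithful on points.

If $|S|>2$, then $n=4$ and $\alpha,\beta$ lie in a subdiagram of type $B_3$. Its longest element needs the letter $\alpha$ three times, since antipodal vertices of the cube and of the cuboctahedron are at distance three. This contradicts $(\dagger)$. Hence $S=\{\alpha,\beta\}$, and the points and lines are the cosets of the two maximal parabolic subgroups. Finally, $G\le\operatorname{Aut}X$ by Lemma 4.2. ∎

## 6. Affine action on a line

We assume case (A) until the end of Section 8. In the next two lemmas, $K$ is intransitive on points.

**Lemma 6.1.** *There is a prime $r\mid\sigma$ such that $O_r(H)$ fixes exactly one element of $\bar{\mathcal P}$. This element is fixed by $N$.*

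*Proof.* Let $g$ be the greatest common divisor of $\sigma$ and all the numbers $q_T-1$. Proposition 4.1(3) gives $g\ge(q^{1/J}-1)/2>e|W|$. So there is a prime $r$ with $g_r>(e|W|)_r$. The Bruhat decomposition gives $|\bar X:B|\equiv|W|\pmod g$. Hence $|\bar G:O_r(H)|_r=(e|W|)_r<\sigma_r$, and $(**)$ applies. ∎

**Lemma 6.2.** *If $N\le Y\le\bar X$, then $|\bar X:Y|=O(|\bar X:Y|_p^2)$. If $Y$ is also a $p'$-group, then $|Y:H|=O(1)$.*

*Proof.* By (L1) and (L2), $O_p(Y)=1$. Apply Theorem 2.5, and write $Y_1/Y_2=\prod S_i$. Since $H$ is an abelian $p'$-subgroup of $Y$, (L3) gives
$$|H|=O\Big(|Y_2|\prod_i\frac{|S_i|}{|S_i|_p^2}\Big)=O\big(|Y|/|Y|_p^2\big).$$
Comparing with $|\bar X|=O(|U|^2|H|)$ proves the first assertion. If $Y$ is a $p'$-group, then $Y_1$ is abelian and has order $O(|H|)$. ∎

**Lemma 6.3.** *The group $O_p(X_\ell)$ induces $V$ on $\ell$. The image of $X_\ell$ in $\operatorname{Aut}(\mathbb F_{q_0})$ has bounded $p$-part.*

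*Proof.* Apply Theorem 2.5 to the image of $X_\ell$ in $X/K$. It shows that the composition factors of order $p$ in $X_\ell/O_p(X_\ell)$ have bounded product. Now $O_p(X_\ell)$ induces $1$ or $V$, and $|V|=q$ is unbounded. Both assertions follow. ∎

## 7. The affine case for quadrangles

In this section $n=4$. The count in the first lemma is adapted from [4, Lemma 3.1].

**Lemma 7.1.** *Let $M\ne1$ be a normal subgroup that is intransitive on points. Then its orbits have size $bs+1$, where each point of $\ell\setminus\{P\}$ is collinear with $b$ points of $P^M\setminus\{P\}$. Either $b=t$ or $b+1\mid s-1$. If $M$ is a $p$-group, then either the orbits have size $q$, with $b=1$ and $p=2$, or they have size $q^2$, with $b=t=q+1$.*

*Proof.* No orbit contains two collinear points. Two orbits joined by an edge induce a regular bipartite graph, whose valency $b+1$ is constant by edge-transitivity. Projecting onto $\ell$ gives $|P^M|=bs+1$.

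The eigenvalues of the quotient graph, multiplied by $b+1$, are eigenvalues of the point graph. If the quotient is complete, then $b=t$. Otherwise it has three eigenvalues, so $(s-1)/(b+1)$ is an algebraic integer.

Finally, a power of $p$ congruent to $1$ modulo $s$ is a power of $q$, and $|P^M|\le st+1<q^3$. ∎

**Lemma 7.2.** *Let $G_\ell\le M\le G$. There is an integer $b\ge0$ such that $|P^M|=(s+1)(bs+1)$ and $|\ell^M|\ge bs+1$, and each point of $P^M$ has $s(b+1)$ neighbours in $P^M$.*

*Proof.* Let each point of $\Omega=P^M$ have $\kappa$ neighbours in $\Omega$ and lie on $j=|M_P:G_{P\ell}|$ lines of $\ell^M$. Projecting onto $\ell$ gives $|\Omega|=(s+1)(\kappa-s+1)$, so $|\ell^M|=j(\kappa-s+1)$.

Each edge lies in $\Omega^g$ for a constant number $\lambda$ of cosets $Mg$. So $|G:M|\,|\Omega|\,\kappa=\lambda vs(t+1)$. Since $|G:M|\,|\Omega|=v(t+1)/j$, we get $\kappa=\lambda js$. Take $b=\lambda j-1$. ∎

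The use of primitive divisors in the next proof follows [1], where the irreducible case is settled.

**Lemma 7.3.** *$K$ is intransitive on points.*

*Proof.* Suppose otherwise. Then $st+1$ is a power of $q$, so $t=q+1$ and $v=q^3$. Let $M\le Z(K)$ be a minimal normal subgroup of $G$. It is semiregular, and it is intransitive by Theorem 2.4. By Lemma 2.1(5), $2q$ divides $q^2$, so $p=2$.

Take a $G$-chief series of $K$ starting with $M$. Since $G=KG_P$, each factor is irreducible under $G_P$, so $K_P$ covers or avoids it. Call the avoided factors *free*. The orbit length of each term of the series is the product of the orders of the free factors below it, and it is a power of $q$. So the free factors have orders $q,q,q$, or $q$ and $q^2$. By coprime action, an element of odd order in $G_P$ that centralizes all free factors fixes every point.

Now $\Phi^*_{2a-2}(2)$ divides $t+1=2(2^{a-1}+1)$, and hence divides $|G_P|$. It is coprime to $|\mathrm{GL}_a(2)|$. So there is a free factor of order $q^2$, on which $G_P$ induces an irreducible group of order divisible by $\Phi^*_{2a-2}(2)$. Theorem 2.6 then contradicts $|G|=2^{O(a)}$. ∎

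**Lemma 7.4.** *$K=1$.*

*Proof.* We begin with an observation: $\bar G$ has no 2-homogeneous action of degree $q$ in which $\bar X$ is transitive. Indeed, the socle would be one of the groups $T$, and the 2-transitive actions of these have degree $1$ modulo $p$.

Suppose that $K\ne1$. If its orbits have size $q^2$, then there are $q$ of them, and each meets $\ell$ once. This contradicts the observation. So the orbits have size $q$, with $b=1$ and $p=2$. Projection is then a $G_{P\ell}$-equivariant bijection from $P^K\setminus\{P\}$ to $\ell\setminus\{P\}$.

Let $Y$ be the kernel of $G$ on $\bar{\mathcal P}$. As $b=1$, the group $Y_P$ has orbits of length at most two on the neighbours of $P$. Thus $|Y_P:Y_{P\ell}|\le2$. Also $Y_{P\ell}$ fixes $\ell$ pointwise, and so fixes $P^K$ pointwise.

Let $M\le Z(K)$ be a minimal normal subgroup of $G$. It has the same orbits as $K$, and $M_P$ fixes $P^K$ pointwise. There are three cases.

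*Case 1: $|M_P|\ge4$.* Each line on $P$ is fixed pointwise by a subgroup of index at most two in $M_P$. So some nonidentity element of $M_P$ fixes at least $(t+1)/3$ of these lines pointwise. It also fixes points opposite $P$. Its fixed structure is a proper subquadrangle of order $(s,t')$ with $t'+1\ge(t+1)/3$, contrary to $st'\le t$.

*Case 2: $M_P=\langle z\rangle$ has order two.* Then $|M|=2q$. Assigning to each point the involution of $M$ that fixes it gives a system of blocks, indexed by $z^G$, on which $K$ acts trivially. By Lemma 3.2, $|z^G|$ is $q$ or $2q-1$. In the first case $G_\ell$ is 2-transitive on the blocks, contrary to the observation. In the second case, Lemma 6.1 shows that $\bar X$ has a subgroup of odd index $2q-1$ containing $N$, contrary to Lemma 6.2.

*Case 3: $M_P=1$.* Now $G_{P\ell}$ acts on $M\setminus\{1\}$ as it does on $\ell\setminus\{P\}$, and so transitively. Thus $G_\ell$ acts irreducibly on $M$ through $\Lambda$, and $V=O_2(\Lambda)$ acts trivially. Hence $E$, and so $X$, centralizes $M$. The group $Y=KY_P$ induces on $M$ a normal subgroup of order at most two of an irreducible group, so it also centralizes $M$. Therefore $s\le|G:C_G(M)|\le|G:XY|=e$, a contradiction. ∎

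**Theorem 7.5.** *Case (A) does not occur for $n=4$.*

*Proof.* We now have $X=\bar X$. Put $R=O_p(X_\ell)$, which is transitive on $\ell$ by Lemma 6.3. By (L1), $R$ lies in the unipotent radical $Q$ of a proper parabolic subgroup of $X$, with $G_\ell\le M:=N_G(Q)$.

*Step 1: at most two lines on $P$ lie in $P^Q$.* Apply Lemma 7.2 to $QG_\ell$, whose orbit on points containing $P$ is $P^Q$. Then $bs+1$ is a power of $p$, so $bs+1=q^i$ for some $i$. As $|G:M|\ge|Q|\ge q|\ell^Q|$, we obtain
$$q^5>(s^2+1)(s^3+1)\ge|\mathcal L|\ge|G:M|\,|\ell^Q|\ge q^{2i+1}.$$
So $b\le1$, and $P$ has at most $2s$ neighbours in $P^Q$.

*Step 2: a root group moves $P$ along $\ell$.* Choose $B$ and $H$ inside $M$, so that $Q\le U$, and take $r$ as in Lemma 6.1. By Lemma 7.2, $r$ does not divide $|P^M|$. So $O_r(H)$ fixes a point of $P^M$. After conjugating in $M$, this point is $P$, and so $N\le X_P$.

Now $H$ preserves $P^Q$. By Step 1, a subgroup $H_0$ of index at most two in $H$ fixes $\ell$, and so normalizes $R$. By (L4), some $Z=R\cap U_\xi$ moves $P$.

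*Step 3: $X$ is simple.* Let $T$ be the simple factor containing $Z$, and let $k$ be the number of factors. The group $R\cap T$ is nontrivial on $\ell$ and is normalized by $\hat y^e\in X$, so it is transitive on $\ell$. Since $|G:N_G(T)|\le k$, each point of $P^T$ lies on at least $(t+1)/k$ lines inside $P^T$. By Lemma 2.2, $T$ has boundedly many orbits on points.

The other factors have unbounded minimal degree, so they fix these orbits. Hence $T$ is transitive, and the other factors are semiregular. But each of them meets $H\le X_P$ nontrivially. So $X=T$.

*Step 4: a triangle.* Suppose that $T$ is not a Suzuki or Ree group. Let $w\in N$ represent the reflection in $\xi$. By (L4), $Z$ and $Z^w$ are opposite root groups of a rank one group. Choose $u\in Z$ moving $P$. The Bruhat decomposition of that group gives $u=u_1w'u_2$, with $u_1,u_2\in Z^w$ and $w'\in N$.

The line $m=\ell^w$ passes through $P$ and is invariant under $Z^w$. The point $P^{u_1^{-1}u}=P^{u_2}$ lies on both $m^u$ and $m$. These lines pass through the distinct points $P^u$ and $P$ of $\ell$. Since there are no triangles, $m=\ell$. Then $w$ normalizes $R$, so the $p$-group $R$ contains $\langle Z,Z^w\rangle$, which is absurd.

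*Step 5: Suzuki and Ree groups.* Put $x=q_T$. By (L2), $X_P$ lies in no proper parabolic subgroup. The lists of maximal subgroups [24, Chapter 4] give the bounds on $|X_P|$ below. The $p'$-element $\hat y^e$ lies in a proper parabolic subgroup, so its order divides $x-1$, $x-1$ or $x^4-1$ respectively. It is irreducible on $V$, which gives the bounds on $q$.

| $T$ | order of $X_P$ at most | $q$ at most |
|---|---|---|
| ${}^2B_2(x)$ | $2(x-1)$ | $x$ |
| ${}^2G_2(x)$ | $x(x^2-1)$ | $x$ |
| ${}^2F_4(x)$ | $2x^{10}$ | $x^4$ |

Edge-transitivity gives $v<qs(t+1)\le2qe|X_P|$. This fails for ${}^2B_2(x)$ and ${}^2F_4(x)$, whose orders are asymptotic to $x^5$ and $x^{26}$. For ${}^2G_2(x)$ we have
$$v\ge x^2(x^2-x+1)>q^2(q^2-3q+3)=(s+1)(s^3+1),$$
contrary to $t\le s^2$. ∎

## 8. The affine case for hexagons and octagons

**Theorem 8.1.** *Case (A) does not occur for $n=6$ or $n=8$.*

*Proof.* *Step 1: $K$ is intransitive, and $p\nmid t(t+1)$.* If $n=6$ and $st=x^2$, then $v_0=(x^2+x+1)(x^2-x+1)$. If $n=8$, then $st$ is even and $v_0=(st+1)(s^2t^2+1)$. In both cases the factors are coprime, so $v$ is not a prime power. Thus $K$ is intransitive.

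By Lemmas 6.1 and 6.2, $v=|P^K|\,|\bar{\mathcal P}|=O(v_p^2)$. Since $v>s^3$, the $p$-part of $v_0$ is unbounded. If $p\mid t$, then $p\nmid v_0$. If $p\mid t+1$, then $st\equiv1\pmod p$, and $(v_0)_p\le3$ (for $n=8$, note that $p$ is odd because $st$ is even). So $p\nmid t(t+1)$ and $p\mid v_0$.

*Step 2: we may assume that $X_P$ is a $p'$-group.* Let $R$ be a Sylow $p$-subgroup of $X_P$. It fixes a line on $P$, which we take to be $\ell$. By Step 1, each fixed vertex has at least two fixed neighbours, so $R$ fixes a sub-$n$-gon $\mathcal S'$.

By Lemma 6.3, a subgroup of bounded index in $R$ acts $\mathbb F_{q_0}$-linearly on $\ell$, and so fixes at least $q_0$ points of $\ell$. Hence $|C_V(R)|\ge q_0^{1/O(1)}$, which tends to infinity.

The group $R$ is a Sylow subgroup of the pointwise stabilizer in $X$ of each edge of the point graph of $\mathcal S'$. By the Frattini argument, $N_G(R)$ is transitive on these edges, and $N_X(R)$ induces the translations by $C_V(R)$ on $\ell$. So $\mathcal S'$ has an order $(s',t')$, with $s'+1=|C_V(R)|$ and $t'\equiv t\pmod p$, and the group induced on its lines is affine.

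Suppose that $t'=1$. For $n=6$ this would give $v_0\equiv1\pmod p$, so $n=8$. The lines and points of $\mathcal S'$ are then the vertices and edges of the incidence graph of a quadrangle of order $(s',s')$. The type-preserving subgroup of $N_G(R)$ satisfies Hypothesis 3.1 on this quadrangle, in case (A). This contradicts Theorem 7.5.

So $\mathcal S'$ is thick. Replace $\mathcal S$ by $\mathcal S'$ and $G$ by the group induced by $N_G(R)$. Apply Proposition 4.1 with $X_0$ the group induced by $N_X(R)$, whose point stabilizers are $p'$-groups. Step 1 applies to the new sequence as well.

*Step 3: a regular element.* Choose $H$ and $N$ fixing $\bar P$. By Lemma 6.2, $c_1=|\bar G_{\bar P}:H|=s^{o(1)}$. So for some $c\le c_1$, the image $h$ of $\hat y^c$ lies in $H$.

The element $\hat y^c$ fixes $\ell$ and exactly one point on it, so its fixed subgraph is a tree. Hence $C_X(\hat y^c)$ fixes a point or a line. Point stabilizers in $X$ are $p'$-groups and $\Lambda$ is affine, so line stabilizers in $X$ are $p$-solvable. Thus $C_X(\hat y^c)$ is $p$-solvable.

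Any perfect subgroup of $C_{\bar X}(h)$ is covered by $C_X(\hat y^c)$: it lifts through the centre of $X/K$ because it is perfect, and through $K$ by coprime action. So $C_{\bar X}(h)$ involves no simple group of Lie type of order divisible by $p$. Therefore $h$ is regular, that is, it lies in a unique maximal torus of the ambient algebraic group.

*Step 4: an orbit that is too small.* By (L1), $\bar E$ lies in the unipotent radical $Q$ of a parabolic subgroup containing $h$. As $h$ is regular, this parabolic subgroup contains $H$. Let $\Omega$ be the union of the $K$-orbits in $\bar P^Q$. It contains $\ell$.

The preimage of $QH$ in $G$ is transitive on $\Omega$ and contains a subgroup of index $c_1$ in $G_P$. So each point of $\Omega$ lies on at least $(t+1)/c_1$ lines inside $\Omega$. Lemma 2.2 gives $|\Omega|/v\ge s^{-o(1)}$. On the other hand, by Lemma 6.2 and (L3),
$$\frac{|\Omega|}{v}\le\frac{|U|}{|\bar X:\bar X_{\bar P}|}=O\Big(\frac1{|U|}\Big)=O(s^{-\delta}).$$
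This is a contradiction. ∎

*Proof of Theorem 1.2.* If no $s_0$ exists, then there is a sequence of counterexamples satisfying Hypothesis 3.1. By Proposition 3.3, a subsequence lies in case (L) or in case (A). Theorem 5.1 rules out the first, and Theorems 7.5 and 8.1 rule out the second. ∎

## 9. Unordered pairs on both sides

*Proof of Theorem 1.3.* Let $G$ be the given group. Both local actions are 2-homogeneous. If both are 2-transitive, the result is [4, Theorem 1.2]. Otherwise, by duality and [15], we may assume that $\Lambda$ has odd order and $s\equiv2\pmod4$. Quadrangles with $s=2$ or $t\le3$ are classical or have order $(5,3)$ [20, Chapter 6]. So assume that $s\ge6$ and $t\ge4$. We derive a contradiction.

Suppose first that $|G|$ is odd. Then $t$ is even, and a minimal normal subgroup $M$ is abelian. By Theorem 2.4 and its dual, $M$ is intransitive on points and on lines. By local primitivity it is semiregular, and no orbit contains two collinear points [11, Lemma 5.1]. Lemma 2.1(5) then says that the even number $s+t$ divides the odd number $st+1$. So $|G|$ is even.

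*The fixed set of an involution.* Let $z$ be an involution. Every line fixed by $z$ is fixed pointwise. Any other line $m$ meets $m^z$. For otherwise $z$ would fix one of the $s+1$ transversals of $m$ and $m^z$, and would swap two of its points.

So the fixed points of $z$ form a geometric hyperplane $\mathcal H_z$. This is an ovoid, the set $P^\perp$ of points collinear with or equal to a point $P$, or a subquadrangle of order $(s,t/s)$; see [20, §2.3]. In each case $z$ fixes at most $(t+1)(t/s+1)$ lines. Two distinct hyperplanes, not both ovoids, share at most $(s+1)(t/s+1)$ points.

*Commuting involutions have the same hyperplane.* Let $z_1,z_2,z_3$ be the involutions of a four-group, and let $F$ be its set of fixed points. If a line $m$ is fixed by no $z_i$, then $m$, $m^{z_1}$ and $m^{z_2}$ meet pairwise. They therefore pass through a single point, which lies in $F$.

If all three hyperplanes are ovoids, then $F$ meets every line, so the three coincide. In general, counting these lines gives
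$$|F|\ge st+1-3(t/s+1)>(s+1)(t/s+1),$$
so they coincide in the remaining cases too.

If $\mathcal H_z=P^\perp$, take a conjugate $z'$ with hyperplane $P'^\perp$, where $P'$ is adjacent to $P$. Then $[z,z']$ fixes $P^\perp\cup P'^\perp$ pointwise, and so is trivial. This contradicts what we just proved, so this type does not occur.

Let $R$ be a Sylow 2-subgroup of $G$. It fixes a point $P$, since $v$ is odd. All its involutions commute with a central one, so they share a hyperplane $\mathcal H$.

*Case 1: $t$ is even.* Then $R$ fixes a line $\ell$ on $P$, so $\mathcal H$ has order $(s,t/s)$. An involution of $R$ moves a line on $P$. The action of $G_P$ on these lines thus has even order, and is 2-transitive. So every $R$-orbit on the $t$ lines on $P$ other than $\ell$ has length divisible by $t_2$. But $R$ permutes the $t/s$ of them that lie in $\mathcal H$. This is impossible, because $s$ is even.

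*Case 2: $t$ is odd.* Then $s\nmid t$, so every involution fixes an ovoid and no line. The group induced by $G_P$ on the lines through $P$ is 2-transitive of even degree at least six, so it contains a four-group. Its kernel has odd order, so $R$ contains a four-group too.

Every involution in the stabilizer $G_{\mathcal H}$ has hyperplane $\mathcal H$. So $G_{\mathcal H}$ is strongly embedded in $G$. By Bender's theorem [6], a Sylow 2-subgroup of a strongly embedded subgroup of 2-rank at least two acts regularly on the remaining cosets. Thus $\mathcal H$ has $|R|+1$ images under $G$, and $R$ is transitive on those other than $\mathcal H$.

Each point lies in $(|R|+1)/(s+1)$ of these ovoids. As $R$ fixes $P$, this number is $1$ or $|R|+1$. Hence $s=|R|$ is a power of two, contrary to $s\equiv2\pmod4$ and $s\ge6$. ∎
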